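\documentclass[11pt,a4paper]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\result}[1]{\par\addvspace{9pt}\noindent\textbf{#1}\ }
\newcommand{\step}[1]{\par\addvspace{5pt}\noindent\textit{#1}\ }
\newcommand{\qedbox}{\hfill$\square$}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator*{\osc}{osc}
\title{A Liouville theorem for forced steady\\ Navier--Stokes flows in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We classify the steady Navier--Stokes flows in the plane that are driven by the same force as a given small flow $V=O(|z|^{-1})$. Every solution that is bounded, or merely $O(|z|^\alpha)$ with $\alpha<1/3$, tends to a constant at infinity, and each constant is the limit of exactly one solution. In particular, $V$ is the only solution that vanishes at infinity. The competing solution is not assumed to be small or symmetric, to satisfy an energy inequality, or to have finite Dirichlet integral. The smallness condition on $V$ does not depend on the limit. The proof bounds the vorticity outside a closed curve by its oscillation on the curve. Together with Amick's function, this excludes a strain at large distances. Together with a heat-equation limit in stream-function coordinates, it shows that a flow which is nearly uniform at its viscous scale stays so at all larger scales.
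\end{abstract}

\section{Introduction}
This paper concerns the system
\begin{equation}\label{NS}
-\Delta U+(U\cdot\nabla)U+\nabla P=f,\qquad \diver U=0\qquad\text{in }\RR^2,
\end{equation}
in the class of smooth solutions such that
\begin{equation}\label{growth}
|U(z)|=O(|z|^\alpha)\quad\text{as }|z|\to\infty,\qquad\text{for some }0\le\alpha<1/3 .
\end{equation}
For $f=0$ these solutions are the constants. Our question is whether, for a small force, there is still exactly one solution for each velocity at infinity, and no other solution.

The unforced statement is due to Gilbarg and Weinberger \cite{GW} for solutions with finite Dirichlet integral ($D$-solutions), and to Koch, Nadirashvili, Seregin, and \v Sver\'ak \cite{KNSS} for bounded solutions. Fuchs and Zhong \cite{FZ} allowed $\alpha<1/7$, and Bildhauer, Fuchs, and Zhang \cite{BFZ} reached the range \eqref{growth}. Sun and Zhang \cite{SZ} recently obtained a half-plane analogue for $D$-solutions with nonzero constant wall velocity.

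When vorticity is produced by a force or an obstacle, the strongest uniqueness theorems also require a nonzero background velocity $B$. Korobkov and Ren \cite{KR} proved that the Finn--Smith flow \cite{FS} is the only $D$-solution past an obstacle when $B\ne0$ is small. Guillod, Korobkov, and Ren \cite{GKR} proved uniqueness of $D$-solutions of \eqref{NS} with limit $B\neq0$ for compactly supported forces, under a smallness condition that degenerates as $B\to0$. Watanabe \cite{Wat} obtained existence and uniqueness among solutions close to $B\ne0$ in $L^{3,\infty}$.

For $B=0$, small solutions with the scale-invariant decay $|z|^{-1}$ were constructed by Yamazaki \cite{Yam} under symmetry assumptions; see also \cite{Gui}. The available uniqueness theorems for such flows restrict the competing solution. In an exterior domain, Nakatsuka \cite{Nak} assumes that it is symmetric and satisfies the energy inequality. In the whole plane, Guillod and Wittwer \cite{GuW} assume the energy inequality and that both solutions have the same mean on a bounded set. The difficulty is that a solution tending to zero might do so very slowly. It could then contain large eddies at all scales and draw energy from infinity.

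Some restriction on growth is necessary. If $h'''(y)=e^{-y^2/2}$, then
\[
U=(x+h'(y),-y)
\]
is an unforced solution with bounded nonconstant vorticity $-h''(y)$. The example also shows that a strain can hold a vorticity layer together against diffusion. Excluding strain is a separate step of our proof.

\result{Theorem 1.1 (Liouville theorem with a force).}
There are absolute constants $\eps_0,C>0$ with the following property. Suppose that \eqref{NS} has a smooth solution $V$ such that, for some $\eps\le\eps_0$,
\begin{equation}\label{small}
|\nabla^kV(z)|\le\eps|z|^{-1-k},\qquad 0\le k\le4 .
\end{equation}
Then every smooth solution satisfying \eqref{growth} has a finite limit at infinity, and every $B\in\RR^2$ is the limit of exactly one smooth solution $U_B$. Moreover, $\nabla U_B\in L^2(\RR^2)$ and
\[
\|U_B-B-V\|_{3}\le C\eps|B|^{1/3}.
\]
In particular, $V$ is the only smooth solution that tends to zero.

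\medskip
For $V=0$ this is the Navier--Stokes theorem of \cite{BFZ}. All $D$-solutions are covered. Indeed, their means on unit discs grow at most logarithmically, and the interior Stokes estimate then gives $|U|=O(\log^2|z|)$. In three dimensions, the analogous uniqueness statement for $B=0$ would contain the Liouville problem for $D$-solutions. No symmetry is needed in Theorem 1.1, but symmetry gives a criterion in terms of $f$ alone.

\result{Corollary 1.2.}
Let $f$ be a smooth vector field invariant under a rotation through $2\pi/n$, $n\ge3$. Suppose that $|\nabla^kf|\le\eps(1+|z|)^{-4-k}$ for $0\le k\le3$, with $\eps$ sufficiently small. Then a solution $V$ as in Theorem 1.1 exists, and the conclusions of that theorem hold. The solution that tends to zero has the symmetry of $f$.

\medskip
Our results do not cover forces with nonzero mean. Nor do they settle the case left open in \cite{SZ}, a half-plane with the wall at rest, where the vorticity produced by the wall is not known to be small.

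After changing the pressure, we may assume that $f=-\Delta V+(V\cdot\nabla)V$, so that
\begin{equation}\label{fsmall}
|\nabla^kf(z)|\le C\eps|z|^{-3-k},\qquad 0\le k\le2 .
\end{equation}
All hypotheses are invariant under rotations and under the scaling $U(z)\mapsto\lambda U(\lambda z)$. If $U\ne V$, we rescale to the first radius at which $|z||U-V|$ reaches a fixed size. At that scale $U$ is of order one and the force is negligible. We must show that $U$ is close to a nonzero constant at every larger scale, although nothing is known in advance about its size there. The argument has three parts.

\smallskip\noindent\textit{An oscillation principle.}
Because the pressure is single-valued, the force emits no net vorticity. It follows that, for every bounded open set $\OO$ containing the disc of radius $r\ge1$,
\[
\sup_{\RR^2\setminus\OO}|\omega|\le\osc_{\partial\OO}\omega+C\eps r^{-2},
\]
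with $C$ independent of $U$. A similar principle holds for a localized version of the function $P+|U|^2/2+\omega\psi$, whose maximum principle was discovered by Amick \cite{Ami}.

\smallskip\noindent\textit{Strain.}
On an annulus where $U$ is close to a pure strain, the vorticity is controlled by the oscillation of Amick's function divided by the square root of the Reynolds number. This is summable over dyadic annuli. A strain, once dominant, therefore persists to infinity, contrary to \eqref{growth}.

\smallskip\noindent\textit{Uniform flow.}
Where $U$ is close to $e_1$, we prove that $|\omega|\le C\eps/r$ outside the tube $\{|x|<r,\ \psi^2<r\}$. Otherwise a rescaled vorticity converges to a solution of the heat equation that is regular across the origin. The oscillation principle, applied to smaller tubes, then forces the rescaled vorticity to tend to zero, which contradicts its normalization. A heat-equation limit in these coordinates was used by Zhang \cite{Zha} for Leray's approximations under an energy threshold. Here there is no energy bound, and the oscillation principle takes its place.

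\smallskip
Sections 2, 3, and 4 treat these three parts in turn. Section 5 constructs the flows $U_B$ and proves Theorem 1.1. Appendix A contains the only use of the exponent $1/3$. Appendix B collects kernel bounds and proves Corollary 1.2.

\subsection*{Notation}
We write $z=(x,y)=x+iy$, $D_r=\{|z|<r\}$, and $J(a,b)=(-b,a)$. For $U=(u,v)$ we set
\[
U=(\psi_y,-\psi_x),\quad \psi(0)=0,\quad \omega=v_x-u_y=-\Delta\psi,\quad w=u-iv,\quad \LL=-\Delta+U\cdot\nabla .
\]
A dyadic number is one of $1,2,4,\dots$. The norm of $L^{p,\infty}$ is $\|\cdot\|_{p,\infty}$. Except in Appendix A, constants never depend on $\alpha$ or on the constant in \eqref{growth}.

We use the following standard consequence of the interior Stokes estimates \cite{Gal}. A distributional solution in $L^q_{\rm loc}$, $q>2$, with smooth force is smooth. Its local $C^{k+1,1/2}$ norms are bounded in terms of its local $L^q$ norms and the local $C^k$ norms of the force.

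\section{Basic estimates and decomposition of the vorticity}
Let $0<\eps\le1$. By an \emph{$\eps$-flow} we mean a smooth solution of \eqref{NS}--\eqref{growth} whose force, now denoted by $g$, satisfies
\[
|g|+(1+|z|)|\nabla g|\le\eps(1+|z|)^{-3}.
\]
In Sections 2--4, $U$ is an $\eps$-flow. Its vorticity satisfies $\LL\omega=\curl g$. We put
\[
W(R)=\sup_{|z|\ge R}|\omega| .
\]
If $\LL\theta=\curl h$ and $\zeta$ is a cutoff, testing with $\zeta^2\theta$ gives
\begin{equation}\label{cacc}
\int\zeta^2|\nabla\theta|^2\le C\int\theta^2\bigl(|\nabla\zeta|^2+|U\cdot\nabla\zeta^2|\bigr)+C\int\zeta^2|h|^2 .
\end{equation}

\result{Lemma 2.1.}
Let $h\in C_c^\infty(D_r;\RR^2)$ and $H=r\|h\|_\infty$. Let $\theta$ solve $\LL\theta=\curl h$ in $D_L$, with $\theta=0$ on $\partial D_L$. Then $|\theta|\le CH$, and there is a function $\gamma$ with
\begin{equation}\label{gamma}
\nabla\gamma=\psi\nabla\theta+J\nabla\theta+h .
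\end{equation}
For every open set $\OO$ with $D_r\subset\OO\Subset D_L$,
\begin{equation}\label{oscL}
\sup_{D_L\setminus\OO}|\theta|\le\osc_{\partial\OO}\theta,\qquad
\osc_{D_L\setminus\OO}\gamma\le\osc_{\partial\OO}\gamma .
\end{equation}
If $L>2r$, then $\osc_{D_L\setminus D_{2r}}\gamma\le CH(1+\sup_{D_{2r}}|\psi|)$.

\step{Proof. Step 1: the principle for $\theta$.}
Integration of the equation gives $\int_{\partial D_L}\partial_n\theta=0$. If $\theta$ were positive on $\partial\OO$, the maximum principle and Hopf's lemma would give $\partial_n\theta<0$ on $\partial D_L$. The same applies to $-\theta$. Thus $\min_{\partial\OO}\theta\le0\le\max_{\partial\OO}\theta$, and the maximum principle yields the first inequality in \eqref{oscL}.

\step{Step 2: the principle for $\gamma$.}
The curl of the right-hand side of \eqref{gamma} is $-\LL\theta+\curl h=0$, so $\gamma$ exists. Outside the support of $h$,
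\[
\nabla\theta=\frac{\psi\nabla\gamma-J\nabla\gamma}{1+\psi^2}.
\]
Taking the curl gives $\Delta\gamma+b\cdot\nabla\gamma=0$ with a smooth field $b$. On $\partial D_L$ we have $\nabla\gamma=(\psi n+Jn)\partial_n\theta$. Hence $\nabla\gamma$ vanishes wherever its tangential component does. By Hopf's lemma, an extremum of $\gamma$ over $\overline{D_L}\setminus\OO$ can lie on $\partial D_L$ only if $\gamma$ is constant on the adjacent component. Both extrema are therefore attained on $\partial\OO$.

\step{Step 3: the bounds.}
The drift disappears when the equation is tested with $(\pm\theta-t)_+$. Stampacchia's truncation argument \cite{Sta} therefore gives, for $\varrho\le L$ and with $C$ independent of $U$,
\[
\sup_{D_\varrho}|\theta|\le\max_{\partial D_\varrho}|\theta|+C\varrho\|h\|_\infty .
\]
This settles the case $L\le2r$. If $L>2r$, use $\|\nabla\theta\|_2\le\|h\|_2\le CH$ to choose $\varrho\in(r,2r)$ with $\int_{\partial D_\varrho}|\nabla\theta|\le CH$. Both bounds follow from \eqref{gamma}, from \eqref{oscL} with $\OO=D_\varrho$, and from the last display.\qedbox

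\result{Lemma 2.2.}
For each dyadic $r$ there are smooth functions $\theta_r,\gamma_r$ on $\RR^2$ such that
\begin{gather}
\LL\theta_r=0,\qquad\nabla\gamma_r=\psi\nabla\theta_r+J\nabla\theta_r\qquad\text{for }|z|\ge r,\label{pieces}\\
|\omega|\le C\eps,\qquad|\omega-\theta_r|\le C\eps r^{-2}\qquad\text{in }\RR^2,\label{close}\\
\osc_{|z|\ge2}\gamma_1\le C\eps\Bigl(1+\sup_{D_2}|\psi|\Bigr),\qquad
\osc_{|z|\ge4r}(\gamma_{2r}-\gamma_r)\le\frac{C\eps}{r^2}\Bigl(1+\sup_{D_{4r}}|\psi|\Bigr).\label{incr}
\end{gather}
For every bounded open set $\OO\supset D_r$,
\begin{equation}\label{osc}
\sup_{\RR^2\setminus\OO}|\theta_r|\le\osc_{\partial\OO}\theta_r,\qquad
\osc_{\RR^2\setminus\OO}\gamma_r\le\osc_{\partial\OO}\gamma_r .
\end{equation}
Consequently, for every real $r\ge1$ and every bounded open $\OO\supset D_r$,
\begin{equation}\label{oscom}
\sup_{\RR^2\setminus\OO}|\omega|\le\osc_{\partial\OO}\omega+C\eps r^{-2}.
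\end{equation}

\step{Proof.}
Fix $\chi\in C_c^\infty(D_1)$ with $0\le\chi\le1$ and $\chi=1$ on $D_{1/2}$, and put $\chi_r(z)=\chi(z/r)$. Let $\theta_r^L,\gamma_r^L$ be given by Lemma 2.1 for $h=\chi_rg$, with $\gamma^L_r(0)=0$. The difference $\theta^L_{2r}-\theta^L_r$ corresponds to $h=(\chi_{2r}-\chi_r)g$, for which $H\le C\eps r^{-2}$. For $r\ge2L$ we have $\LL(\omega-\theta^L_r)=0$ in $D_L$. Summing over dyadic radii, we obtain for every dyadic $r$
\[
|\theta_1^L|\le C\eps,\qquad|\omega-\theta^L_r|\le C\eps r^{-2}+\max_{\partial D_L}|\omega|\qquad\text{in }D_L .
\]
By Lemma A.1, the last term tends to zero along a sequence $L\to\infty$. Interior estimates and a diagonal argument give smooth limits $\theta_r,\gamma_r$. The assertions of Lemma 2.1 pass to the limit.\qedbox

\medskip
For dyadic $R\ge2$, define
\[
m(R)=\osc_{|z|\ge R}\gamma_{R/2}.
\]
For all $R>0$, define the mean velocity, the mean strain, and a measure of the vorticity by
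\begin{gather*}
a(R)=\frac1{2\pi i}\oint_{\partial D_R}\frac{w\dd z}{z},\qquad
S(R)=\frac1{2\pi i}\oint_{\partial D_R}\frac{w\dd z}{z^2},\\
I(R)=RW(R)+\sup_{z\in\RR^2}\int_{D_R}\frac{|\omega(\xi)|}{|\xi-z|}\dd\xi .
\end{gather*}
By \eqref{growth}, $S(R)\to0$ as $R\to\infty$.

\result{Lemma 2.3.}
For $|z|\le2R$ and $r\ge R$,
\begin{gather}
|w(z)-a(R)-S(R)z|\le CI(R),\label{affine}\\
I(r)+|a(r)-a(R)|\le C\frac rRI(R),\qquad|S(r)-S(R)|\le\int_R^rW(\varrho)\frac{\dd\varrho}\varrho .\label{drift}
\end{gather}

\step{Proof.}
We have $\bar\partial w=-i\omega/2$. By Stokes' formula, $a(r)-a(R)$ and $S(r)-S(R)$ are the integrals of $\bar\partial w/(\pi\xi)$ and $\bar\partial w/(\pi\xi^2)$ over $D_r\setminus D_R$. This gives \eqref{drift}; the bound for $I(r)$ is immediate. Next apply the Cauchy--Pompeiu formula in $D_r$, use
\[
\frac1{\xi-z}=\frac1\xi+\frac z{\xi^2}+\frac{z^2}{\xi^2(\xi-z)}\qquad\text{for }|\xi|\ge R,
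\]
and let $r\to\infty$. The result is
\[
w(z)=a(R)+S(R)z+\frac i{2\pi}\int_{D_R}\frac{\omega(\xi)}{\xi-z}\dd\xi
+\frac i{2\pi}\int_{|\xi|>R}\frac{z^2\omega(\xi)}{\xi^2(\xi-z)}\dd\xi ,
\]
which implies \eqref{affine}.\qedbox

\section{Exclusion of strain}
\result{Lemma 3.1.}
There is an absolute constant $K_0\ge1$ with the following property. Let $R\ge2$ be dyadic, $S_0\in\mathbb C$, and $\sigma=|S_0|$. Suppose that $K:=\sqrt\sigma R\ge K_0$ and
\[
|w-S_0z|\le\sigma|z|/10\qquad\text{on }A=\{R<|z|<4R\}.
\]
Then
\[
W(4R)\le\tfrac14W(R)+C\,\frac{m(R)}K+C\eps R^{-2}.
\]

\step{Proof. Step 1: the sets where $\psi$ is small.}
Cover $A$ by a fixed number of discs of radius $R/10$ with centres $z_0\in A$. On the intersection of such a disc with $A$ we have $|w-S_0z_0|\le\sigma|z_0|/4$. There the derivative of $\psi$ in one fixed direction is at least $\sigma R/2$. Every line meets this intersection in at most two intervals. Hence
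\begin{equation}\label{meas}
|A\cap\{|\psi|<t\}|\le Ct/\sigma=CtR^2/K^2,\qquad t>0 .
\end{equation}

\step{Step 2: gradient bounds.}
Write $\theta=\theta_{R/2}$, $\gamma=\gamma_{R/2}$, $W'=\sup_A|\theta|$, and $A'=\{2R<|z|<3R\}$. Add a constant to $\gamma$ so that $|\gamma|\le m(R)$ on $A$. Note that $|U|\le5K^2/R$ on $A$.

With a radial cutoff, \eqref{cacc} gives $\int_{A'}|\nabla\theta|^2\le CW'^2K^2$. For $t\ge K$, multiply the radial cutoff by a cutoff of $\psi/t$. Since $U\cdot\nabla\psi=0$, we still have $|\nabla\zeta|^2+|U\cdot\nabla\zeta^2|\le CK^2/R^2$. Thus \eqref{meas} gives $\int_{A'\cap\{|\psi|<t\}}|\nabla\theta|^2\le CW'^2t$. By Cauchy--Schwarz and \eqref{meas}, for all $t>0$,
\begin{equation}\label{L1}
\int_{A'\cap\{|\psi|<t\}}|\nabla\theta|\le CW'R\min\Bigl\{\sqrt{t/K}+t/K,\ \sqrt t\Bigr\}.
\end{equation}

\step{Step 3: a corrected vorticity.}
Let $0<\lambda<1$, $s=\lambda K$, and $b(t)=t/(s^2+t^2)$. By \eqref{pieces}, the function $\Theta=\theta-\gamma b(\psi)$ satisfies
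\[
\nabla\Theta=\frac{s^2}{s^2+\psi^2}\nabla\theta-b(\psi)J\nabla\theta-\gamma b'(\psi)\nabla\psi .
\]
Split $A'$ into $\{|\psi|<s\}$ and the sets $\{2^{j-1}s\le|\psi|<2^js\}$, $j\ge1$. For the three terms use, respectively, the first bound in \eqref{L1}, the second bound in \eqref{L1}, and \eqref{meas}. Summation gives
\[
\frac1R\int_{A'}|\nabla\Theta|\le CW'\bigl(\sqrt\lambda+s^{-1/2}\bigr)+C\frac{m(R)}s .
\]
The right-hand side therefore bounds the oscillation of $\Theta$ on some circle $\partial D_\varrho\subset A'$. Since $|\gamma b(\psi)|\le m(R)/s$, the same holds for $\theta$. Fix $\lambda$ small, and then $K_0$ large, so that the coefficient of $W'$ is at most $1/4$. The lemma follows from \eqref{osc} and \eqref{close}.\qedbox

\result{Proposition 3.2.}
For all $M\ge1$ and $0<\delta<1$ there is $\kappa>0$ with the following property. If $R\ge2$ is dyadic, $|U|\le M$ on $\partial D_R$, and
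\[
I(R)+\sqrt R\,m(R)+\eps\le\kappa,
\]
then $R|S(R)|\le\delta$.

\step{Proof.}
Put $\sigma=|S(R)|$ and suppose that $\sigma R>\delta$. By definition, $\sigma R\le M$ and $|a(R)|\le M$. Fix a dyadic $L\ge\max\{100M/\delta,K_0/\sqrt\delta\}$ and set $R_j=4^jLR$. Then
\[
K_j:=\sqrt\sigma R_j\ge4^jK_0\sqrt R .
\]
We prove by induction that
\begin{equation}\label{ind}
W(R_j)\le A_0\kappa2^{-j}/R .
\end{equation}
The constant $A_0\ge1$ is chosen below in terms of $M,\delta$, and $\kappa$ is then taken small. Constants $C'$ depend only on $M,\delta$. The case $j=0$ follows from $RW(R)\le\kappa$.

Suppose that \eqref{ind} holds up to the index $j$. By \eqref{drift},
\begin{equation}\label{persist}
|S(r)-S(R)|\le(\log L+4A_0)\kappa/R\le\sigma/100,\qquad R\le r\le R_{j+1}.
\end{equation}
For $R\le|z|\le R_{j+1}$, Lemma 2.3 with $r=|z|$ gives
\[
|w-S(R)z|\le M+\frac{\sigma|z|}{100}+\frac{C\kappa|z|}R\le M+\frac{\sigma|z|}{50}.
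\]
For $|z|\ge LR$ this is at most $\sigma|z|/10$, so Lemma 3.1 applies at the radius $R_j$.

The last display and \eqref{affine} also give $1+\sup_{D_r}|\psi|\le C'r^2/R$ for $R\le r\le R_{j+1}$. By \eqref{incr}, each doubling of the radius in this range increases $m$ by at most $C'\kappa/R$. Therefore $m(R_j)\le C'(1+j)\kappa/\sqrt R$, and Lemma 3.1 yields
\[
W(R_{j+1})\le\tfrac14W(R_j)+C'\kappa2^{-j}/R .
\]
The induction closes with $A_0=4C'+1$. Thus \eqref{persist} holds for all $r\ge R$, which contradicts $S(r)\to0$.\qedbox

\section{Nearly uniform flows}
Suppose that $|U-e_1|\le1/2$ in $D_R$. Then $|\psi-y|\le|z|/2$, and the map $z\mapsto(x,\psi)$ is injective on $D_R$, with Jacobian $u\in[1/2,3/2]$. Set
\[
d=\max\{|x|,\psi^2\},\qquad T_r=\{z\in D_R:d<r\},\qquad Q_r=\{(t,s):|t|<r,\ s^2<r\}.
\]
For $1\le r\le R/8$, this map takes $T_r$ onto $Q_r$, and
\begin{equation}\label{tube}
D_{\sqrt r/2}\subset T_r\subset D_{4r},\qquad|T_r|\le8r^{3/2}.
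\end{equation}
We shall use the coordinates $t=x/r$, $s=\psi/\sqrt r$, in which the area element is $r^{3/2}u^{-1}\dd t\dd s$. For $\varphi(z)=\phi(t,s)$,
\begin{equation}\label{chain}
rU\cdot\nabla\varphi=u\phi_t,\qquad
r\Delta\varphi=|U|^2\phi_{ss}-\sqrt r\,\omega\phi_s-2r^{-1/2}v\phi_{ts}+r^{-1}\phi_{tt}.
\end{equation}

\result{Lemma 4.1.}
There are absolute constants $\eta\in(0,1/2]$, $\eps_1>0$, and $C$ with the following property. If $\eps\le\eps_1$ and $|U-e_1|\le\eta$ in $D_R$, then
\[
N(r):=\sup_{\RR^2\setminus T_r}|\omega|\le C\eps/r,\qquad1\le r\le R/32 .
\]
Note that the conclusion also bounds $\omega$ outside $D_R$, where $U$ is not assumed to be close to $e_1$.

\step{Proof. Step 1: normalization.}
Otherwise, for each large $k$ there is an $\eps$-flow with $\eps\le k^{-2}$ and $|U-e_1|\le1/k$ in $D_R$, for which $rN(r)$ exceeds $X:=k\eps$ somewhere in $[1,R/32]$. We omit the index $k$ where possible. Note that $X\to0$.

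The function $N$ is continuous, and $N\le C\eps$ by \eqref{close}. Let $r$ be the first point at which $rN(r)=X$. Then $r\ge k/C\to\infty$, and
\begin{equation}\label{major}
|\omega|\le\frac X{\max\{1,\min\{d,r\}\}}\quad\text{in }T_{4r},\qquad\int_{T_{4r}}\omega^2\le CX^2 .
\end{equation}
Regard $\Omega_k=r\omega/X$ as a function of $(t,s)\in Q_4$. It is bounded by $1+1/\max\{|t|,s^2\}$, which belongs to $L^{5/4}(Q_4)$. Along a subsequence, $\Omega_k\rightharpoonup\Omega$ in that space.

\step{Step 2: the limit is regular at the origin.}
Let $\phi\in C_c^\infty(Q_4)$. Since $|\nabla\varphi|\le C/\sqrt r$ and $\|g\|_1\le C\eps$,
\[
\Bigl|\int\omega(\Delta\varphi+U\cdot\nabla\varphi)\Bigr|=\Bigl|\int\varphi\curl g\Bigr|\le C\eps/\sqrt r .
\]
Multiply by $\sqrt r/X$ and use \eqref{chain} and \eqref{major}. We obtain
\[
\Bigl|\int_{Q_4}\Omega_k(\phi_t+\phi_{ss})\Bigr|\le o(1)+\frac CX\int_{T_{4r}}\omega^2+\frac{C\eps}X\le o(1)+CX+\frac Ck .
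\]
Thus $\Omega_t=\Omega_{ss}$ in all of $Q_4$, and $\Omega$ is smooth.

\step{Step 3: convergence on most vertical segments.}
Let $Q'=I_1\times I_2$ be a rectangle compactly contained in $Q_4\setminus\{0\}$. On the preimage of a slightly larger rectangle we have $|z|\ge c\sqrt r$. Hence
\begin{equation}\label{away}
|\omega|\le CX/r,\qquad|g|\le C\eps r^{-3/2},\qquad|\nabla g|\le C\eps r^{-2}
\end{equation}
there. By \eqref{cacc} with a cutoff in $(t,s)$, the $L^2$ norm of $|\nabla\omega|+|g|$ on the preimage of $Q'$ is at most $CXr^{-3/4}$. Together with the weak form of the vorticity equation, this gives
\[
\|\partial_s\Omega_k\|_{L^2(Q')}\le C,\qquad
\Bigl|\int\Omega_k\phi_t\Bigr|\le C\bigl(\|\phi_s\|_2+r^{-1/2}\|\phi_t\|_2\bigr),\quad\phi\in C_c^\infty(Q').
\]
Take $\phi=\phi_1(t)\phi_2(s)$ with $\phi_2$ fixed. By the second inequality and the Hahn--Banach theorem, $\int\Omega_k\phi_2\dd s$ is the sum of a function bounded in $H^1(I_1)$ and a function of size $O(r^{-1/2})$ in $L^2(I_1)$. It therefore converges strongly in $L^2(I_1)$. By density this holds for every $\phi_2\in L^2(I_2)$.

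Now expand $\Omega_k$ in the cosine basis of $I_2$. The first inequality controls the tails uniformly, so $\Omega_k\to\Omega$ in $L^2(Q')$. The one-dimensional inequality $\|F\|_\infty^2\le C\|F\|_2\|F\|_{H^1}$ then yields
\begin{equation}\label{lines}
\int_{I_1}\sup_{s\in I_2}|\Omega_k-\Omega|^2\dd t\longrightarrow0 .
\end{equation}

\step{Step 4: uniform convergence away from the origin.}
Fix $p=(t_0,s_0)\in Q_4\setminus\{0\}$ and $0<\delta<1$. Choose $0<h<1$ and $M\ge1$ so that the square of half-side $h$ about $p$ is compactly contained in $Q_4\setminus\{0\}$, and so that $|\Omega-\Omega(p)|\le\delta$ and $|\Omega_k|,|\Omega|\le M$ on it. Put $\ell=\delta h^2/M$. By \eqref{lines}, for large $k$ there are $t_1\in(t_0-\ell,t_0-\ell/2)$ and $t_2\in(t_0+\ell/2,t_0+\ell)$ such that $|\Omega_k-\Omega|\le\delta$ on the corresponding vertical segments of the square. Let
\[
\phi=2\delta+2Mh^{-2}\bigl[(s-s_0)^2+3(t-t_1)\bigr].
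\]
Then $|\Omega_k-\Omega(p)|\le\phi$ on the boundary of $(t_1,t_2)\times(s_0-h,s_0+h)$. Inside this rectangle, \eqref{chain} and \eqref{away} give
\[
r\LL\varphi=2Mh^{-2}+o(1),\qquad|r\LL\Omega_k|=r^2X^{-1}|\curl g|\le C/k .
\]
The comparison principle gives $|\Omega_k-\Omega(p)|\le\phi$ there. Moreover, $\phi\le16\delta$ for $|t-t_0|\le\ell/2$ and $(s-s_0)^2\le\ell$. Hence $\Omega_k\to\Omega$ locally uniformly in $Q_4\setminus\{0\}$.

\step{Step 5: the oscillation principle.}
For fixed $0<\tau<1$, apply \eqref{oscom} to $\OO=T_{\tau r}\supset D_{\sqrt{\tau r}/2}$. This gives
\[
1=\frac{rN(r)}X\le\osc_{\partial Q_\tau}\Omega_k+\frac C{\tau k}\longrightarrow\osc_{\partial Q_\tau}\Omega .
\]
For small $\tau$ this contradicts the continuity of $\Omega$ at the origin.\qedbox

\result{Lemma 4.2.}
Under the assumptions of Lemma 4.1, let $R\ge R_*:=2^{11}$ be dyadic. Then
\begin{equation}\label{point}
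|\omega|\le C\eps\Bigl(\frac1{1+d}+\frac1R\Bigr)\quad\text{in }D_R,\qquad I(R)+\sqrt R\,m(R)\le C\eps .
\end{equation}

\step{Proof.}
The first bound and $RW(R)\le C\eps$ follow from Lemma 4.1 and \eqref{close}. In the coordinates $(x,\psi)$ one sees that $(1+d)^{-1}$ is bounded in $L^{5/3}(D_R)\cap L^\infty(D_R)$, independently of $R$. Since $|z|^{-1}\in L^{5/2}+L^1$, we obtain $I(R)\le C\eps$.

Let $r=R/32$, and choose a dyadic $\varrho\in(\sqrt r/8,\sqrt r/4]$. Outside $T_r$ we have $\LL\theta_\varrho=0$ and $|\theta_\varrho|\le C\eps/r$. By \eqref{cacc} and Cauchy--Schwarz,
\[
\int_{T_{3r}\setminus T_{2r}}|\nabla\theta_\varrho|\le C\eps .
\]
Since $|\nabla d|\le C\sqrt r$ on this set, the coarea formula gives $r'\in(2r,3r)$ with $\int_{\partial T_{r'}}|\nabla\theta_\varrho|\le C\eps/\sqrt r$. The total variation of $\psi$ along $\partial T_{r'}$ is $4\sqrt{r'}$, and
\[
\nabla(\gamma_\varrho-\psi\theta_\varrho)=J\nabla\theta_\varrho-\theta_\varrho\nabla\psi .
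\]
Thus the oscillation of $\gamma_\varrho$ on $\partial T_{r'}$ is at most $C\eps/\sqrt r$. By \eqref{osc}, the same holds on $\{|z|\ge R\}$.

For dyadic $\varrho'\in[\varrho,R/4]$, we have $|\psi|\le6\varrho'$ in $D_{4\varrho'}$. By \eqref{incr}, the oscillation of $\gamma_{2\varrho'}-\gamma_{\varrho'}$ on $\{|z|\ge R\}$ is at most $C\eps/\varrho'$. Summation gives $m(R)\le C\eps/\sqrt R$.\qedbox

\result{Theorem 4.3 (Persistence of uniform flow).}
There is an absolute constant $\eps_2>0$ with the following property. Let $U$ be an $\eps$-flow with $\eps\le\eps_2$, $U(0)=e_1$, and $|U-e_1|\le\eta$ in $D_{R_*}$. Then $U$ has a limit $B$ at infinity, and
\[
\|U-B\|_\infty+\|U-B\|_{3,\infty}\le C\eps .
\]

\step{Proof. Step 1: induction on the radius.}
Suppose that $|U-e_1|\le\eta$ in $D_R$ for a dyadic $R\ge R_*$. Lemma 4.2 and Proposition 3.2, with $M=2$ and $\delta=\eta/4$, give $R|S(R)|\le\eta/4$ if $\eps_2$ is small. By \eqref{affine},
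\[
|w(z)-w(0)|\le2R|S(R)|+CI(R)\le\eta/2+C\eps\le\eta\qquad\text{in }D_{2R}.
\]
Hence $|U-e_1|\le\eta$ in $\RR^2$, and \eqref{point} gives
\begin{equation}\label{global}
|\omega|\le C\eps/(1+d)\qquad\text{in }\RR^2 .
\end{equation}
In particular, $\|\omega\|_q\le C\eps$ for $5/3\le q\le\infty$. The Cauchy transform of $\bar\partial w=-i\omega/2$ is therefore bounded by $C\eps$ and tends to zero at infinity. It differs from $w$ by a bounded entire function. Thus $B$ exists and $\|U-B\|_\infty\le C\eps$.

\step{Step 2: the head pressure.}
The function $\Phi=P+|U|^2/2$ satisfies
\begin{equation}\label{head}
\nabla\Phi=J\nabla\omega-\omega\nabla\psi+g .
\end{equation}
Let $\Sigma_1=T_4$, and let $\Sigma_r=T_{4r}\setminus\overline{T_r}$ for dyadic $r\ge2$. By \eqref{cacc} and \eqref{global},
\[
\int_{\Sigma_r}\bigl(|\nabla\omega|^2+|g|^2+r^{-1}\omega^2\bigr)\le C\eps^2r^{-3/2}.
\]
In the coordinates $(t,s)$ we have $\partial_t=ru^{-1}U\cdot\nabla$ and $\partial_s=\sqrt r\,u^{-1}\partial_y$. The term $\omega\nabla\psi$ does not contribute to $\partial_t\Phi$. Hence the $(t,s)$-gradient of $\sqrt r\,\Phi$ has $L^2$ norm at most $C\eps$ on the image of $\Sigma_r$, which is $Q_4$ or $Q_4\setminus\overline{Q_1}$. The Sobolev--Poincar\'e inequality gives constants $c_r$ with
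\[
\|\Phi-c_r\|_{L^4(\Sigma_r)}\le C\eps r^{-1/8}.
\]
Comparison on $\Sigma_r\cap\Sigma_{2r}$ gives $|c_r-c_{2r}|\le C\eps r^{-1/2}$. Normalize $P$ so that $c_r\to0$. Then
\[
\int_{\RR^2}\Phi^4\le C\eps^4,\qquad\int_{\RR^2\setminus T_r}\Phi^4\le C\eps^4r^{-1/2}\quad(r\ge1).
\]
By \eqref{tube} and Chebyshev's inequality, $|\{|\Phi|>\eps r^{-1/2}\}|\le Cr^{3/2}$ for every $r>0$. Thus $\|\Phi\|_{3,\infty}\le C\eps$.

\step{Step 3: the velocity.}
Since $w=2i\partial\psi$, equation \eqref{head} is equivalent to
\[
\bar\partial(w^2)=-2\partial(\Phi+i\omega)+g_1-ig_2 .
\]
The Beurling transform is bounded on $L^{3,\infty}$, and the Cauchy transform of $g_1-ig_2$ is bounded by $C\eps/(1+|z|)$. Hence $w^2$ is the sum of a function with $L^{3,\infty}$ norm at most $C\eps$ and an entire function in $L^\infty+L^{3,\infty}$. The latter is constant, and equals $w_\infty^2$, where $w_\infty=B_1-iB_2$. Finally, $|w+w_\infty|\ge1$, so $\|w-w_\infty\|_{3,\infty}\le C\eps$.\qedbox

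\section{Existence and rigidity}
We return to \eqref{NS}, with $V$ and $f$ satisfying \eqref{small} and \eqref{fsmall}. Write
\[
F(Z)=V\otimes Z+Z\otimes V+Z\otimes Z .
\]
The kernels $G$, $E$, and $E_0$ are defined in Appendix B. The first lemma is a perturbation argument in the space used in \cite{Wat}.

\result{Lemma 5.1.}
There is an absolute constant $c_0>0$ with the following property. If $\eps$ is small and $B\ne0$, then \eqref{NS} has exactly one solution $U_B$ with
\[
\|U_B-B-V\|_{3,\infty}\le c_0|B|^{1/3}.
\]
It is smooth, tends to $B$, has finite Dirichlet integral, and satisfies $\|U_B-B-V\|_3\le C\eps|B|^{1/3}$.

\step{Proof.}
By scaling and rotation, assume that $B=e_1$. Then $Z=U-e_1-V$ must satisfy
\[
-\Delta Z+\partial_xZ+\nabla P=-\partial_xV-\diver F(Z),\qquad\diver Z=0 .
\]
A solution of the homogeneous system in $L^{3,\infty}$ has Fourier transform supported at the origin, and so vanishes. Thus, for $Z\in L^{3,\infty}$, the system is equivalent to
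\begin{equation}\label{fixed}
Z=-\partial_xG*V-\nabla E*F(Z).
\end{equation}
We have $\|V\|_{2,\infty}\le C\eps$. By Lemma B.1, $\partial_xG\in L^{6/5}$ and $\nabla E\in L^{3/2,\infty}\cap L^{2,\infty}$. The H\"older and Young inequalities in Lorentz spaces \cite{ONe} give, for both $Y=L^3$ and $Y=L^{3,\infty}$,
\begin{gather*}
\|\partial_xG*V\|_3\le C\eps,\qquad
\|\nabla E*(V\otimes Z+Z\otimes V)\|_Y\le C\eps\|Z\|_Y,\\
\|\nabla E*(Z\otimes Z')\|_Y\le C\|Z\|_Y\|Z'\|_Y .
\end{gather*}
The contraction principle gives a solution with $\|Z\|_3\le C\eps$, and uniqueness in a ball of fixed radius in $L^{3,\infty}$.

By interior regularity, $Z$ is smooth with bounded gradient. Since $Z\in L^3$, it tends to zero. Finally, $\nabla V$ and $F(Z)$ belong to $L^2$, and the Fourier symbols of $\partial_xG$ and $\nabla^2E$ are bounded. Hence $\nabla Z\in L^2$ by \eqref{fixed}.\qedbox

\result{Lemma 5.2.}
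There is an absolute constant $\eta_0>0$ with the following property. Let $\eps\le\eta_0$, let $U$ be a smooth solution of \eqref{NS}, and put $Z=U-V$. If $|z||Z|\le\eta_0$ in $D_R$, then
\[
|Z(z)|\le C(R|z|)^{-1/2}\qquad\text{in }D_R .
\]

\step{Proof.}
By scaling, assume that $R=1$. Put $M=\sup_{D_1}|z|^{1/2}|Z|<\infty$. Then
\begin{equation}\label{stokes}
-\Delta Z+\nabla P=-\diver F(Z),\qquad|F(Z)|\le3\eta_0M|z|^{-3/2}\qquad\text{in }D_1 .
\end{equation}
Since $|\nabla E_0|\le C/|z|$, the field $Z'=-\nabla E_0*(\mathbf 1_{D_1}F(Z))$ satisfies $|Z'|\le C\eta_0M|z|^{-1/2}$. The difference $Z-Z'$ solves the homogeneous Stokes system in $D_1$, so it is biharmonic. Representing a cutoff of it by the biharmonic fundamental solution gives
\[
\sup_{D_1}|Z-Z'|\le C\sup_{D_1\setminus D_{1/2}}|Z-Z'|\le C\eta_0(1+M).
\]
Thus $M\le C\eta_0(1+M)$, which proves the lemma for small $\eta_0$.\qedbox

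\step{\textbf{Proof of Theorem 1.1.}}
Put $U_0=V$. By Lemma 5.1, it suffices to show that, for small $\eps$, every smooth solution satisfying \eqref{growth} is one of the flows $U_B$. Suppose that this fails for sequences $V_k,f_k,U_k$ with $\eps_k\to0$. Set $Z_k=U_k-V_k\not\equiv0$.

\step{Step 1: the viscous scale.}
If $|z||Z_k|\le\eta_0$ held everywhere, Lemma 5.2 with $R\to\infty$ would give $Z_k=0$. Hence there is a first radius at which $|z||Z_k|$ reaches $\eta_0$. Rescale so that this radius is one. Then
\begin{equation}\label{norm}
\max_{|z|=1}|Z_k|=\eta_0,\qquad|Z_k|\le C|z|^{-1/2}\quad\text{in }D_1 .
\end{equation}
By \eqref{fsmall} and interior regularity, a subsequence of $U_k$ converges in $C^3_{\rm loc}(D_1\setminus\{0\})$ to a field $U_*$. By dominated convergence, $Z_k\to U_*$ in $L^3(D_1)$. Also $|V_k\otimes Z_k|\le C\eps_k|z|^{-3/2}$. We may therefore pass to the limit in \eqref{stokes} in the whole disc. Thus $U_*\in L^3(D_1)$ solves the unforced equations in $D_1$, and is smooth there.

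\step{Step 2: replacement near the origin.}
Choose the additive constants in the stream functions and pressures so that $\psi_k\to\psi_*$ in $C^4$ and $P_k\to P_*$ in $C^2$ on $\{1/4\le|z|\le1/2\}$. Take $\chi\in C_c^\infty(D_{1/2})$ equal to one on $D_{1/4}$. Let $\widetilde U_k$ be the flow with stream function $\chi\psi_*+(1-\chi)\psi_k$ and pressure $\chi P_*+(1-\chi)P_k$.

Its force vanishes in $D_{1/4}$, equals $f_k$ outside $D_{1/2}$, and tends to zero in $C^1$ in between. Hence $\widetilde U_k$ is an $\eps_k'$-flow with $\eps_k'\to0$.

\step{Step 3: the limit is a nonzero constant.}
By \eqref{close}, the vorticity of $\widetilde U_k$ tends to zero uniformly. By \eqref{affine}, on each fixed disc $\widetilde w_k$ differs from a complex affine function by $o(1)$. Since $\widetilde U_k=U_*$ in $D_{1/4}$, these affine functions converge. Thus $\widetilde w_k\to a+Sz$ locally uniformly in $\RR^2$.

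For these flows, $I(2)\to0$, and $m(2)\to0$ by \eqref{incr}. Proposition 3.2 with $R=2$ gives $S=0$. Hence $\widetilde U_k$ converges locally uniformly to a constant vector $B_*$, and $U_*\equiv B_*$. By \eqref{norm}, $|B_*|=\eta_0$.

\step{Step 4: conclusion.}
After the fixed rotation and scaling that take $B_*$ to $e_1$, Theorem 4.3 applies to $\widetilde U_k$ for large $k$. Thus $U_k$ has a limit $B_k$ at infinity, $B_k\to B_*$, and $\|\widetilde U_k-B_k\|_{3,\infty}\to0$. Consequently,
\[
\|U_k-B_k-V_k\|_{3,\infty}\le C\bigl(\|Z_k-B_k\|_{L^3(D_1)}+\|\widetilde U_k-B_k\|_{3,\infty}+\|V_k\|_{L^3(|z|>1)}\bigr)\longrightarrow0 .
\]
For large $k$, Lemma 5.1 identifies $U_k$ with the flow $U_{B_k}$ associated with $V_k$. The family $\{U_B\}$ is preserved by the rescaling in Step 1, so this contradicts the choice of $U_k$.\qedbox

\appendix
\section{Decay of the vorticity on a sequence of circles}
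The exponent in the next lemma is that of \cite{BFZ}. We give a direct proof that allows a force.

\result{Lemma A.1.}
For every $\eps$-flow there are radii $L_j\to\infty$ such that $\max_{\partial D_{L_j}}|\omega|\to0$.

\step{Proof.}
For $R\ge1$, let $\zeta$ be a standard cutoff supported in $A=\{R<|z|<4R\}$ and equal to one on $\{2R<|z|<3R\}$. Fix an integer $k\ge2$, and set
\[
M=1+\sup_A|U|,\qquad\mu^2=\frac{M^3}R,\qquad X_p=\int|\zeta\omega|^p,\qquad Y=\int\zeta^{2k}\omega^{2k-4}|\nabla\omega|^2 .
\]
Writing one factor of $\omega$ as $\curl U$ and integrating by parts gives
\[
X_{2k}\le CMX_{2k}^{1/2}\bigl(Y^{1/2}+R^{-1}X_{2k-2}^{1/2}\bigr).
\]
Test the vorticity equation with $\zeta^{2k}\omega^{2k-3}$. Since $|\curl g|\le CR^{-4}\le C\mu M/R$ on $A$, we find
\[
Y\le C\frac MR\bigl(X_{2k-2}+\mu X_{2k-3}\bigr).
\]
Hence $X_{2k}\le C(\mu^2X_{2k-2}+\mu^3X_{2k-3})$. The inequalities of Young and H\"older give $X_p\le C\mu^pR^2$ for $p\le2k$. Thus
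\[
Y+R^{-2}X_{2k-2}\le CMR\mu^{2k-2}.
\]
On some circle of radius between $2R$ and $3R$, the right-hand side bounds, up to a constant, both the mean square and the squared oscillation of $\omega^{k-1}$. By \eqref{growth}, it is $O(R^{1+\alpha-(k-1)(1-3\alpha)})$. This tends to zero when $k$ is large.\qedbox

\section{Kernel estimates and symmetric forces}
The Stokes fundamental tensor is $E_0=-\frac1{4\pi}\bigl(\log|z|\,\mathrm{Id}-z\otimes z/|z|^2\bigr)$. With $\mathcal K_0$ the modified Bessel function, put
\[
G=\frac1{2\pi}e^{x/2}\mathcal K_0(|z|/2),\qquad H=G+\frac1{2\pi}\log|z|,\qquad
E=\begin{pmatrix}G-H_x&-H_y\\-H_y&H_x\end{pmatrix}.
\]
Then $G$ is the fundamental solution of $-\Delta+\partial_x$, and $E$ is the Oseen fundamental tensor; see \cite[Chapter VII]{Gal}.

\result{Lemma B.1.}
We have $\partial_xG\in L^{6/5}$ and $\nabla E\in L^{3/2,\infty}\cap L^{2,\infty}$.

\step{Proof.}
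For $|z|\le1$, both functions are $O(|z|^{-1})$. For $|z|\ge1$, put $s=|z|-x$, so that $y^2\le2|z|s$. The asymptotic expansion of $\mathcal K_0$ gives
\[
|\partial_xG|\le C|z|^{-3/2}e^{-s/4},\qquad|\nabla G|+|\nabla^2G|\le C|z|^{-1}e^{-s/4}.
\]
Since $\int_{\partial D_r}e^{-cs}\le C\sqrt r$, the first assertion follows. Moreover,
\[
|\nabla E|\le C\min\bigl\{|z|^{-1},(|x|+y^2)^{-1}\bigr\}\qquad\text{in }\RR^2,
\]
which gives the second.\qedbox

\step{\textbf{Proof of Corollary 1.2.}}
The construction is of the type used in \cite{Yam,Gui}. We solve
\[
V=E_0*f-\nabla E_0*(V\otimes V)
\]
among continuous fields invariant under the given rotation, with norm $\sup(1+|z|)|V|$. Symmetry gives $\int f=0$, and hence $|E_0*f|\le C\eps/(1+|z|)$.

Let $F$ be an invariant symmetric tensor field with $|F|\le(1+|z|)^{-2}$. The matrix $\int_{D_r}F$ is symmetric and commutes with a rotation of order at least three, so it is a multiple of the identity. Its contraction with $\nabla E_0$ vanishes, because $\diver E_0=0$. For $|z|\ge1$ we may therefore subtract $\nabla E_0(z)$ from the kernel on $D_{|z|/2}$, and obtain
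\[
|\nabla E_0*F(z)|\le\frac C{|z|^2}\int_{|\xi|<|z|/2}\frac{\dd\xi}{|\xi|}+C\int_{|\xi|>|z|/2}\frac{\dd\xi}{|z-\xi||\xi|^2}\le\frac C{|z|}.
\]
For $|z|\le1$ the convolution is bounded. The contraction principle gives an invariant solution with $|V|\le C\eps/(1+|z|)$. Scaled interior estimates give $|\nabla^kV|\le C\eps(1+|z|)^{-1-k}$ for $k\le4$. Theorem 1.1 now applies.\qedbox

\end{document}
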